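\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Extended states for random graphs with given degrees]{Smooth spectral densities and extended states\\ for sparse random graphs with given degrees}
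\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random graph with given degrees, whose limiting degree law is non-constant, has an exponential moment, and has minimum $d\ge3$. We prove that, outside a finite set of energies, the limiting empirical spectral distribution (ESD) has a $C^\infty$ density, and the adjacency operator of the limiting Galton--Watson tree has purely absolutely continuous spectrum in $(-d,d)$. No smallness of the degree fluctuations is assumed. Among degree laws with minimum $d$ and maximum $\Delta$, a localized phase can occur if and only if $\Delta>1+d^2/4$. For every mixture of degrees $3$ and $4$, the density is smooth on the whole line.

The proof rests on a real form of the resolvent recursion. Branching makes its fixed points smooth, a complex structure provides a stable one, and a mass transport argument shows that fixed points exist at all but finitely many energies.
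\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectrum of a random graph $\mathsf G_n$ with prescribed degrees, either the configuration model or the uniform simple graph, when the average degree stays bounded. Suppose that the empirical law of the degrees converges, with its first two moments, to the law $q_j=\PP(D=j)$ of a variable $D$. Let $d$ and $\Delta\le\infty$ be the minimum and the supremum of its support. We assume throughout that
\begin{equation}\label{eq:ass}
3\le d<\Delta\,,\qquad \EE e^{cD}<\infty\quad\text{for some }c>0\,.
\end{equation}
This covers all non-constant bounded laws with $d\ge3$. It also covers the Poisson law conditioned to be at least $d$, which is the degree law of the $d$-core of a sparse Erd\H{o}s--R\'enyi graph.

The local limit of $\mathsf G_n$ is the unimodular Galton--Watson tree $(T,o)$. Its root has $D$ children, and the offspring $N$ of any other vertex has law $p_j=(j+1)q_{j+1}/\EE D$. We put
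\[
k=d-1\,,\quad K=\Delta-1\,,\quad m=\EE N\,,\quad \varphi(s)=\EE s^N\,,\quad \Sigma=(-2\sqrt K,2\sqrt K)\,.
\]
The adjacency operator $A$ of $T$ is a.s.\ essentially self-adjoint \cite{BLS11}. Its spectrum is $\overline\Sigma$, because $\|A\|\le2\sqrt K$ and $T$ contains arbitrarily large balls of the $j$-regular tree whenever $q_j>0$. Let $\mu_o$ be the spectral measure of $A$ at the root. By Bordenave and Lelarge \cite{BL10}, the ESD of $\mathsf G_n$ converges weakly, in probability, to $\mu=\EE\mu_o$.

For diverging degrees, Dembo, Lubetzky and Zhang \cite{DLZ} identified the limiting ESD as a free multiplicative convolution and determined the regularity of its density. They noted the lack of comparable information for bounded degrees, giving mixtures of degrees $3$ and $4$ as an example. Coste and Salez \cite{CS21} later posed the problem of finding the Lebesgue decomposition of $\mu$, and analyzed $\mu$ at the single energy $0$. It is known that $\mu$ has a continuous part (Bordenave, Sen and Vir\'ag \cite{BSV17}), and that it has finitely many atoms if $\Delta<\infty$ (Salez \cite{Sal20}).

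The spectral type of $A$ itself is the subject of quantum percolation. Absolutely continuous spectrum was established by Keller \cite{Kel12} and Bordenave \cite{Bor15} for offspring laws close to a point mass, and by Arras and Bordenave \cite{AB23} for laws with small relative fluctuations. These results are perturbative, and to our knowledge they are also the only published source of an absolutely continuous part in $\mu$. In the opposite direction, Becker and Oltman \cite{BO26} recently showed that barely supercritical percolation clusters on regular trees have no absolutely continuous spectrum. Keller \cite{Kel11} asked whether a Galton--Watson tree without leaves has purely singular spectrum once its offspring law is far from deterministic. Under \eqref{eq:ass}, we show that this never happens.

\subsection{Regularity of the limit and extended states}

\begin{theorem}\label{thm:main}
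Assume \eqref{eq:ass}. There is a finite set $\cE\subset\Sigma$, consisting of eigenvalues of trees with at most $2^{d-1}\EE[D^2]/q_d$ vertices, for which the following hold.
\begin{enumerate}[(a)]
\item On $\RR\setminus\cE$, the limiting ESD $\mu$ has a $C^\infty$ density. It is strictly positive on $\Sigma\setminus\cE$ and vanishes outside $\Sigma$.
\item Almost surely, the spectrum of $A$ in $(-d,d)\setminus\cE$ is purely absolutely continuous, and $\mu_o$ has a positive density a.e.\ in $(-d,d)\cap\Sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:34}
Suppose that $D\in\{3,4\}$, with $0<q_4<1$. Then $\cE=\emptyset$. Thus $\mu$ has a density in $C^\infty(\RR)$, positive exactly on $(-2\sqrt3,2\sqrt3)$, and $A$ a.s.\ has purely absolutely continuous spectrum in $(-3,3)$. If $q_4\le\frac1{10}$, then $A$ a.s.\ has pure point spectrum in a neighborhood of $\pm2\sqrt3$.
\end{corollary}

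\begin{remark}
In general, $\cE$ cannot be omitted. Let $D\in\{3,\Delta\}$, with half of the half-edges of each kind. When $\Delta>24$, the vertices of degree $3$ having only neighbors of degree $\Delta$ outnumber the vertices of degree $\Delta$ by a positive fraction of $n$. This forces an atom at $0$.
\end{remark}

The disorder here is discrete, so spectral averaging is not available, and all regularity has to come from branching. For $w$ in the closed upper half-plane $\overline\CC_+$, let $P_w$ be the law on $\RR$ with characteristic function $\hat P_w(t)=e^{iwt}$, $t\ge0$. This is a Cauchy law or a point mass, and we write $P=P_i$. Let $J$ be the pushforward by $x\mapsto-1/x$, and set
\begin{equation}\label{eq:Phi}
\Phi_z(\nu)=J\big(P_z*\varphi(\nu)\big)\,,\qquad \varphi(\nu)=\sum_jp_j\nu^{*j}\,,\qquad z\in\overline\CC_+\,.
\end{equation}
A \emph{fixed point} always means a probability measure on $\RR$. For real $z=E$, it is a solution of
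\begin{equation}\label{eq:rde}
X\stackrel d=-\big(E+X_1+\dots+X_N\big)^{-1}\,,
\end{equation}
where the $X_i$ are independent copies of $X$, independent of $N$.

\begin{proposition}\label{prop:smooth}
For $E\in\RR$, every fixed point of $\Phi_E$ has a density $\rho$, and $(1+x^2)\rho(x)$ extends to a $C^\infty$ function on the circle $\RR\cup\{\infty\}$. If $E\in\Sigma$, this function is strictly positive.
\end{proposition}

Proposition \ref{prop:smooth} is proved in \S\ref{sec:smooth}. In \S\ref{sec:esd} we prove Theorem \ref{thm:main}(a). We show there that $\Phi_z$ has a unique fixed point $\nu_z$ for $z\in\CC_+$, and that it has smooth boundary values $\nu_E$ on $\RR\setminus\cE$.

\subsection{Locating the localized phase}

For $z\in\overline\CC_+\setminus\cE$, let $B_1,B_2,\dots$ be i.i.d.\ with law $m^{-1}P_z*\varphi'(\nu_z)$, where $\varphi'(\nu)=\sum_jjp_j\nu^{*(j-1)}$. Define
\begin{equation}\label{eq:Lambda}
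M(b)=\begin{pmatrix}0&-1\\1&b\end{pmatrix},\quad \Psi_n=M(B_1)\cdots M(B_n)\,,\quad \Lambda(z)=m\lim_{n\to\infty}\big(\EE\|\Psi_n\|^{-1}\big)^{1/n}.
\end{equation}
The limit exists by supermultiplicativity.

\begin{proposition}\label{prop:crit}
The function $\Lambda$ is continuous on $\RR\setminus\cE$, and the following hold a.s.
\begin{enumerate}[(a)]
\item In $\{E\in\Sigma\setminus\cE:\Lambda(E)>1\}$, the spectrum of $A$ is purely absolutely continuous and $\mu_o$ has an a.e.\ positive density.
\item In $\{E\notin\cE:\Lambda(E)<1\}$, the spectrum of $A$ is pure point.
\end{enumerate}
\end{proposition}

Theorem \ref{thm:main}(b) follows from this and a deterministic fact: for $|E|<d$, the equation $A\phi=E\phi$ has an exponentially decaying solution on every tree of minimum degree $d$. The threshold $d$ is sharp in the following sense. (Note that $2\sqrt K\le d$ is equivalent to $\Delta\le1+d^2/4$.)

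\begin{corollary}\label{cor:sharp}
Assume \eqref{eq:ass} with $\Delta<\infty$. There is $\epsilon=\epsilon(\Delta)>0$ such that the following hold a.s.
\begin{enumerate}[(a)]
\item If $\Delta\le1+d^2/4$, or if $q_\Delta\ge1-\epsilon$, then the whole spectrum of $A$ outside $\cE$ is purely absolutely continuous.
\item If $\Delta>1+d^2/4$ and $q_d\ge1-\epsilon$, then $A$ has pure point spectrum in a neighborhood of $\pm2\sqrt K$.
\end{enumerate}
\end{corollary}

Proposition \ref{prop:crit}, Theorem \ref{thm:main}(b) and both corollaries are proved in \S\ref{sec:type}. We make no claim about the spectral type on $\{\Lambda=1\}$, or about local eigenvalue statistics of $\mathsf G_n$.

\begin{remark}
Several ideas come from the Anderson model on the regular tree. The condition $\Lambda=1$ corresponds to the criterion of Abou-Chacra, Thouless and Anderson \cite{ATA73}. For potentials with a density, Aizenman and Warzel \cite{AW13} showed that $\ell^1$-growth of the Green function produces extended states through rare resonances, and Aggarwal and Lopatto \cite{AgL25} located the mobility edge at large degree. Our proof of Proposition \ref{prop:crit}(a) implements the mechanism of \cite{AW13}, and part (b) follows Aizenman \cite{Aiz94} in bounding the total variation of spectral measures. A real form of the recursion appears in Miller and Derrida \cite{MD94}. The implicit function theorem was applied to its Fourier transform, near explicit solutions, in \cite{AK92,Kle98}.
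\end{remark}

\section{Smoothness of fixed points: Proof of Proposition \ref{prop:smooth}}\label{sec:smooth}

We identify measures with their densities, and matrices in $SL_2$ with M\"obius maps, so that $M(b)x=-1/(x+b)$. Write $\br x=(1+|x|^2)^{1/2}$ and $e_x=(x,1)/\br x$. For $\Psi\in SL_2(\RR)$,
\begin{equation}\label{eq:deriv}
\Psi'(x)=\br{\Psi x}^2\br x^{-2}\,|\Psi e_x|^{-2}\,.
\end{equation}
The positive constants $c,C$ may change from line to line.

For $s\ge0$, let $\cY_s$ be the space of real functions $\rho$ on $\RR$ such that $r=\br x^2\rho$, as a function of $\vartheta=2\arctan x$, lies in the Sobolev space $H^s$ of the circle. Set $\|\rho\|_s=\|r\|_{H^s}$ and $\cY_\infty=\bigcap_s\cY_s$. The map $J$ rotates the circle by $\pi$, so it is an isometry of $\cY_s$. Compactly supported elements of $H^s(\RR)$ belong to $\cY_s$. Hence, fixing $\chi\in C_c^\infty(\RR)$ equal to $1$ near $0$,
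\begin{equation}\label{eq:cut}
\rho\mapsto(1-\chi)J\rho\quad\text{is bounded from $H^s(\RR)$ to $\cY_s$}\,.
\end{equation}

\begin{lemma}\label{lem:alg}
Let $s\ge0$.
\begin{enumerate}[(a)]
\item $\cY_s$ embeds in $H^s(\RR)\cap L^1(\RR)$, and $\partial_x$ is bounded from $\cY_{s+1}$ to $\cY_s$.
\item $\|\rho*\rho'\|_s\le C\|\rho\|_s\|\rho'\|_s$ for $\rho,\rho'\in\cY_s$, and $\lim_j\|\rho^{*j}\|_s^{1/j}\le\|\rho\|_{L^1}$.
\item Convolution with $P_z$ is bounded on $\cY_s$, locally uniformly and strongly continuously in $z\in\overline\CC_+$. In particular, convolution with a compactly supported finite measure is bounded on $\cY_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be an integer, $\rho\in\cY_\infty$ and $u=\hat\rho|_{(0,\infty)}$. We claim that
\begin{equation}\label{eq:norm}
\|\rho\|_s\asymp\sum_{0\le a\le s}\ \sum_{0\le b\le a+s+1}\|t^au^{(b)}\|_{L^2(0,\infty)}\,.
\end{equation}
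For $s=0$ this is Plancherel's identity. Differentiating $r$ in $\vartheta$ replaces $\rho$ by $\frac12\partial_x(\br x^2\rho)$, and so replaces $u$ by $-\frac{it}2(u-u'')$. This bounds the left side of \eqref{eq:norm} by the right side.

For the converse, if $r$ is a trigonometric polynomial then $u$ is a polynomial times $e^{-t}$. Subtracting an element of a fixed finite-dimensional space of such polynomials, we may assume that the derivatives of $r$ of orders less than $s$ vanish at $x=\infty$. In the variable $y=1/x$ we have $\rho=y^2\tilde r(y)$, where $\tilde r=r/(1+y^2)$. So $\rho^{(a)}$ is a combination of the functions $y^{2+a+l}\tilde r^{(l)}(y)$, $l\le a$. Hardy's inequality bounds $y^{l-s}\tilde r^{(l)}$ in $L^2(-1,1)$ by $C\|\rho\|_s$. Therefore $\|\br x^{a+s+1}\rho^{(a)}\|_{L^2}\le C\|\rho\|_s$ for $a\le s$. Up to a constant, $t^au^{(b)}$ is the transform of $\partial_x^a(x^b\rho)$, and \eqref{eq:norm} follows.

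For integer $s$, parts (a) and (c) are immediate from \eqref{eq:norm}. It also gives $\|u^{(l)}\|_\infty\le C\|\rho\|_s$ for $l\le s$. In a Leibniz expansion of order $b\le2s+1$, at most one factor carries more than $s$ derivatives. We estimate the most differentiated factor in $L^2$, with the weight $t^a$, and the others in $L^\infty$. This proves the product bound. It also shows that $\|\rho^{*j}\|_s=O(j^{2s+1})$ when $\rho\in\cY_\infty$ and $\|\rho\|_{L^1}\le1$, since then $|u|\le1$.

Linear and bilinear interpolation extend (a), (c) and the product bound to real $s$. Finally, the spectral radius is subadditive on a commutative Banach algebra, so the last assertion of (b) extends from the dense subspace $\cY_\infty$ to $\cY_s$.
\end{proof}

By \eqref{eq:ass}, the series $\varphi$ has radius of convergence larger than $1$, and $p_0=p_1=0$. Hence $\rho\mapsto\varphi(\rho)$ and $\rho\mapsto\varphi'(\rho)$ are analytic $\cY_s$-valued maps in a neighborhood of the probability densities in $\cY_s$.

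\begin{proof}[\textbf{Proof of Proposition \ref{prop:smooth}}]
Let $\nu$ be a fixed point. Steps I--III show that most of $\nu$ is generated by uniform contractions, and deduce that $\nu$ has a density. Steps IV and V make this density smooth, and Step VI shows that it is positive.

\step{I} We first show that $\nu$ has no atoms. Let $a(x)=\nu(\{x\})$. By \eqref{eq:rde} and the triangle inequality in $\ell^2$,
\[
\|a\|_2\le\sum_jp_j\|a^{*j}\|_2\le\|a*a\|_2\le\sum_xa(x)\|a(\cdot-x)\|_2\le\|a\|_2\,.
\]
If $a\ne0$, equality forces $\sum_x a(x)=1$ and forces the translates of $a$ by points of its support to coincide. Then $\nu=\delta_x$ with $x\neq0$, and $E+Nx$ is constant. This contradicts \eqref{eq:ass}.

As $N\ge2$, we may write \eqref{eq:rde} as $X\stackrel d=-1/(W+X_1+X_2)$, with $W$ independent of $(X_1,X_2)$. Iterate this on a binary tree of depth $n$. For any given leaf, the value at the root is $\Pi_nX'$. Here $X'\sim\nu$ is the value at the leaf, and $\Pi_n=M_1\cdots M_n$ is an independent product of i.i.d.\ copies of $M=M(W+X)$. We claim that
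\begin{equation}\label{eq:contract}
\Pi_n'(X')\to0\quad\text{in probability}\,.
\end{equation}
We use Furstenberg's martingale \cite{Fur63}. The measures $(\Pi_n)_*\nu$ form a bounded martingale in the space $H^{-1}$ of the circle. Thus $\sum_n\EE f(\Pi_n)<\infty$, where $f(\Pi)=\EE\|(\Pi M)_*\nu-\Pi_*\nu\|_{H^{-1}}^2$. The function $f$ is continuous. It is positive, since $W+X$ is not constant and distinct translates of $\nu$ differ. Hence $\|\Pi_n\|\to\infty$ in probability. As $X'$ is independent of $\Pi_n$ and non-atomic, also $|\Pi_ne_{X'}|\to\infty$ in probability. Since $\Pi_nX'\sim\nu$, \eqref{eq:deriv} gives \eqref{eq:contract}.

\step{II} Call a $C^2$ function $F$ on a box \emph{admissible} if $\theta\le\partial_iF\le\frac14$ and $|\partial_i\partial_jF|\le1/\theta$ on that box. We construct $\theta,\ell,v_0>0$ and finite families $\cM_n$ of probability measures such that:
\begin{enumerate}[(i)]
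\item each $\sigma\in\cM_n$ has variance at least $v_0$, and the convex hull $I_\sigma$ of its support has length at most $\ell$;
\item each member of $\cM_{n+1}$ is a mixture of laws $F_*(\sigma\otimes\sigma')$, with $\sigma,\sigma'\in\cM_n$ and $F$ admissible on $I_\sigma\times I_{\sigma'}$;
\item $\nu$ dominates a positive combination $\nu^{(n)}$ of members of $\cM_n$, of mass at least $0.9$.
\end{enumerate}

Single out three leaves of a binary tree of large fixed depth. The root value is $F(X_1,X_2,X_3)$, where $F$ is a random rational function independent of the three leaf values. By \eqref{eq:contract}, we can choose the depth so that, with probability at least $0.99$, all three partial derivatives lie in $(0,\frac18)$. Then choose $\theta,\ell,R$ so that, with probability at least $0.98$, the root value lies in $[-R,R]$ and $F$ is admissible on $\prod_i[X_i-\ell,X_i+\ell]$. Fix $L$ intervals of length $\ell$, called bins, such that every interval of length $\ell/2$ meeting $[-R,R]$ lies in a bin. As $\nu$ is non-atomic, all probability measures $\sigma\le100L\nu$ have variance at least some $v_0>0$.

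To define $\cM_0$, split $\nu|_{[-R,R]}$ among the bins, discard the pieces of mass less than $1/(100L)$, and normalize the rest.

Suppose that $\cM_n$ is given. By (iii) we can sample the $X_i$ independently with labels in $\cM_n\cup\{\dagger\}$, so that $\dagger$ has probability at most $0.1$ and $X_i$ has law $\sigma$ given the label $\sigma$. With probability at least $0.972$, two or more of the three labels differ from $\dagger$. Let $\sigma,\sigma'$ be the first two of these. Condition on $F$, on the labels, and on the remaining variable, so that $F$ becomes a function of two variables. With probability at least $0.952$, the conditioning produces a function that is admissible on $I_\sigma\times I_{\sigma'}$ and whose image meets $[-R,R]$. This image has length at most $\ell/2$, and we assign the conditional law of the root value to the first bin containing it. Integrating gives one measure per bin, and their sum is dominated by $\nu$. Discard those of mass less than $1/(100L)$ and normalize the rest. This defines $\cM_{n+1}$, and the retained mass is at least $0.942$.

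\step{III} Iterating (ii) $h$ times writes $\sigma\in\cM_n$ as a mixture of laws $H_*(\sigma_1\otimes\dots\otimes\sigma_{2^h})$ with $\sigma_i\in\cM_{n-h}$. As the arguments range over $\prod_iI_{\sigma_i}$, an intermediate value $j$ levels above the leaves moves by at most $2^{-j}\ell$. So the chain rule gives, on this box and with $C$ independent of $h$,
\begin{equation}\label{eq:dist}
\theta^h\le\partial_iH\le4^{-h}\,,\qquad\sup\partial_iH\le C\inf\partial_iH\,,\qquad|\partial_i\partial_jH|\le C\,.
\end{equation}

Next, for any $\delta\in[4^{-n}\ell,\ell]$, each $\sigma\in\cM_n$ is a mixture of laws with support of diameter at most $\delta$ and variance at least $c\delta^2$. To see this, apply (ii) repeatedly, each time conditioning on the second variable. After $j$ steps the components are $\psi_*\sigma'$ with $\sigma'\in\cM_{n-j}$, and $\psi$ satisfies \eqref{eq:dist} with $h=j$. Stop as soon as $\ell\sup\psi'\le\delta$. At that time $\inf\psi'\ge\theta\delta/(C\ell)$, and (i) gives the variance bound.

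Now fix a large $t$, take $h$ with $2^h\asymp(\log t)^2$, and let $n$ be large in terms of $t$. For each $H$ as above, decompose $\sigma_i$ at the scale $\delta_i=1/(t\sup\partial_iH)\le\theta^{-h}/t$. On a product of components, replace $tH$ by its first-order Taylor polynomial. The error is at most $C4^h\theta^{-2h}/t$. The Taylor polynomial is a sum of $2^h$ independent variables. By \eqref{eq:dist}, each of them has range of length at most $1$ and variance at least $c$. Hence
\[
|\hat\sigma(t)|\le(1-c)^{2^h}+C4^h\theta^{-2h}/t\le Ct^{-3/4}\,.
\]
Any weak limit point of $\nu^{(n)}$ therefore has a square-integrable density. It is dominated by $\nu$, so the singular part of $\nu$ has mass $s\le0.1$. But \eqref{eq:rde} implies $s\le\varphi(s)\le s^2$. Thus $s=0$, and $\nu$ has a density $\rho$.

\step{IV} We show that $\rho\in\cY_0$. For $\lambda\ge1$, let $\tau=\tau(\lambda)$ be the mass of $(\rho-\lambda P)_+$. Let $j\ge2$. After removing the $j$-fold convolution of this excess, which has mass at most $\tau^2$, the density $\rho^{*j}$ is bounded by $j\lambda$. Since $\rho=\Phi_E(\rho)$, there is thus $0\le\tilde\rho\le\rho$, of mass at least $1-\tau^2$, with $\tilde\rho(x)\le C\lambda x^{-2}$.

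A sum of $j$ terms that equals $y$ has a term of modulus at least $|y|/j$. So $\tilde\rho^{*j}(y)\le C\lambda j^3y^{-2}$. Combining the two bounds, $\rho^{*j}\le C\lambda j^3P$ after removing mass at most $(j+1)\tau^2$. We sum against $p_j$, translate by $E$, and use $JP=P$, to get
\[
\tau(C\lambda)\le(m+1)\tau(\lambda)^2\,.
\]
As $\tau(\lambda)\to0$, it decays faster than any power of $\lambda$. Hence $\rho/P\in L^2(P)$, that is, $\rho\in\cY_0$.

\step{V} The transform of $J\rho=P_E*\varphi(\rho)$ is bounded by $|\hat\rho|^2$, so it is integrable. In $\hat\rho(t)=\int e^{-it/y}J\rho(y)\,dy$, the range $|y|>R$ contributes $O(R^{-1/2})$, by Cauchy--Schwarz. For $|y|\le R$, write $J\rho$ as a Fourier integral. The resulting phases have second derivative of modulus at least $2t/R^3$, so van der Corput's lemma bounds this part by $CR^{3/2}t^{-1/2}$. Taking $R=t^{1/4}$ gives $|\hat\rho(t)|\le C\br t^{-1/8}$.

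Suppose that $\rho\in\cY_s$, and let $s'=s+\frac18$. By this decay and Lemma \ref{lem:alg}(a), both $\rho*\rho$ and $J\rho$ lie in $H^{s'}(\RR)$. By \eqref{eq:cut}, $(1-\chi)\rho\in\cY_{s'}$. Lemma \ref{lem:alg} then shows that convolution with $\rho$ is bounded on $\cY_{s'}$, and that $\rho*\rho-(\chi\rho)^{*2}\in\cY_{s'}$. The compactly supported function $(\chi\rho)^{*2}$ is therefore in $H^{s'}(\RR)$, hence in $\cY_{s'}$. So $\rho^{*2}$ and $\rho^{*3}$ lie in $\cY_{s'}$. By Lemma \ref{lem:alg}(b), $\|\rho^{*j}\|_{s'}$ is finite for $j\ge2$ and grows subexponentially. Thus $\rho=\Phi_E(\rho)\in\cY_{s'}$, and by induction $\rho\in\cY_\infty$.

\step{VI} Let $E\in\Sigma$, and fix $j$ with $p_j>0$ and $E^2<4j$. Let $U$ be the open subset of the circle on which $\rho/P>0$. If $x_1,\dots,x_j\in U\cap\RR$, then $-1/(E+\sum_ix_i)\in U$.

Suppose that $\infty\notin U$. The map $f(x)=-1/(E+jx)$ is conjugate to a nontrivial rotation, and $f(U)\subset U$. It has finite order, for otherwise $U$ would be the whole circle. So $f(U)=U$, which implies that $U$ is closed under averages of $j$ points. Its closure in $\RR$ is therefore convex. A proper closed arc cannot be invariant under $f$, so $U$ is dense. But then every real number, in particular $-E$, is a sum of $j$ points of $U$. This gives $\infty\in U$, a contradiction.

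Hence $\rho(x)\ge cx^{-2}$ for large $|x|$. Again every real number is a sum of $j$ points of $U$, so $U$ contains every nonzero point. Finally, $\rho^{*j}(y)\ge cy^{-2}$ for large $|y|$, so $0\in U$.
\end{proof}

\section{Regularity of the limiting ESD}\label{sec:esd}

For $z=E+i\eta\in\CC_+$, let $G=(A-z)^{-1}$. For neighbors $u,v$, let $g_{u\to v}$ be the diagonal resolvent entry at $u$ of the component of $T\setminus\{v\}$ containing $u$. Schur's formula gives
\begin{equation}\label{eq:rec}
-\frac1{g_{u\to v}}=z+\sum_{w\sim u,\,w\ne v}g_{w\to u}\,,\qquad-\frac1{G_{uu}}=z+\sum_{w\sim u}g_{w\to u}\,.
\end{equation}
Given the degree of $o$, the $g_{u\to o}$ are independent copies of $g(z)$, the root resolvent of the Galton--Watson tree with offspring $N$.

We have $P_w*P_{w'}=P_{w+w'}$ and, for $w\ne0$, $JP_w=P_{-1/w}$. So $\nu_z:=\EE P_{g(z)}$ is a fixed point of $\Phi_z$, and
\begin{equation}\label{eq:dos}
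\frac1\pi\Im\,\EE G_{oo}(z)=\sum_jq_j\,\big(P_z*\nu_z^{*j}\big)(0)\,.
\end{equation}
There is no other fixed point. Indeed, $\Phi_z^n(\nu)=\EE P_{g^{(n)}}$, where $g^{(n)}$ is the root resolvent of the first $n$ generations, with a real potential on the last one. These operators converge on finitely supported vectors, which form a core. Hence they converge in the strong resolvent sense, and $g^{(n)}\to g(z)$.

Call $E$ \emph{regular} if $z\mapsto\nu_z$ extends to a real interval around $E$ so that, for every $s$, it is continuous into $\cY_s$ near that interval in $\overline\CC_+$, and $C^\infty$ into $\cY_s$ along it. We define $\cE$ as the set of energies that are not regular.

We shall use a complex structure on the space $\cY_s^0$ of elements of $\cY_s$ with integral zero. Such an element is determined by its Fourier coefficients on the circle of negative index, and we let $\CC$ act by multiplying these. Then $J$ is complex linear. So is $\xi\mapsto\hat\xi(t)$ for $t\ge0$: for $l\ge1$, the function $e^{il\vartheta}/(1+x^2)$ is holomorphic and $O(|x|^{-2})$ in $\CC_+$, so its transform vanishes on $[0,\infty)$. Consequently, convolution with an element of $\cY_s$ is complex linear too.

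\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(a)}]
At a regular energy, $\nu_E$ is a fixed point of $\Phi_E$. By \eqref{eq:dos} and Lemma \ref{lem:alg}, on the regular set $\mu$ has the smooth density
\begin{equation}\label{eq:density}
\varrho(E)=\sum_jq_j\,\nu_E^{*j}(-E)\,.
\end{equation}
This is positive in $\Sigma$ by Proposition \ref{prop:smooth}, and $\mu$ is supported on $\overline\Sigma$. It remains to describe $\cE$. We show that $E$ is regular if $E\notin\Sigma$, or if $\Phi_E$ has any fixed point. Lemma \ref{lem:exist} below then completes the proof.

\step{I} Let $\nu$ be a fixed point of $\Phi_E$. The derivative of $\Phi_E$ at $\nu$ is the complex linear operator
\[
\cK\xi=J(b*\xi)\,,\qquad b=P_E*\varphi'(\nu)\in\cY_\infty\,,\qquad\xi\in\cY_s^0\,.
\]
If $\xi\in\cY_0^0$, then $b*\xi\in H^s(\RR)$ for every $s$. By \eqref{eq:cut}, $\cK\xi$ is the sum of an element of $\cY_\infty$ and the compactly supported function $\chi\cK\xi$. So $\cK^2$ is bounded from $\cY_0^0$ to every $\cY_s^0$, and is compact on each of them. The nonzero spectrum of $\cK$ thus consists of eigenvalues with eigenvectors in $\cY_\infty$, and does not depend on $s$.

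Call $\nu$ \emph{stable} if $\frac12(1+\cK)$ has spectral radius less than $1$. This holds if every eigenvalue of $\cK$ satisfies $|\lambda|\le1$ and $\lambda\ne1$. We claim that $E$ is regular if $\Phi_E$ has a stable fixed point $\nu$.

Fix $s$. By Lemma \ref{lem:alg}, $\Phi_z(\rho)$ and its derivative in $\rho$ are jointly continuous in $(z,\rho)$. So, in an equivalent norm and for $z\in\overline\CC_+$ near $E$, the map $\frac12(\mathrm{id}+\Phi_z)$ is a uniform contraction of a small ball around $\nu$ in $\nu+\cY_s^0$. Its fixed point is continuous in $z$. It is a probability density, being the limit of the iterates of $\nu$. For $z\in\CC_+$ it therefore equals $\nu_z$.

Taking $s=0$, we obtain boundary values $\nu_{E'}$ for $E'$ in an interval around $E$. On a smaller interval they are stable, by upper semicontinuity of the spectral radius. Repeating the argument at each $E'$ gives continuity in every $\cY_s$. Difference quotients in the fixed-point equation now yield
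\[
\partial_E\nu_E=-(1-\cK_E)^{-1}J\,\partial_x\big(P_E*\varphi(\nu_E)\big)\,,
\]
where $\cK_E$ is the derivative at $\nu_E$. If $E\mapsto\nu_E$ is $C^j$ into every $\cY_s$, then by Lemma \ref{lem:alg} so is the right side. The claim follows by induction on $j$.

\step{II} Suppose that $E\in\Sigma$ and that $\Phi_E$ has a fixed point. We find a stable one. The argument is inspired by the theory of holomorphic self-maps of convex domains (cf.\ \cite{Vig85}).

The functional $V(\nu)=\int\log\br x\,d\nu$ is finite at every fixed point, by Proposition \ref{prop:smooth}. It is lower semicontinuous and has tight sublevel sets. Also, a weak limit on $\RR$ of fixed points is a fixed point. So the fixed points minimizing $V$ form a nonempty compact set. In this set, choose $\nu$ maximizing
\[
Q(\nu)=\int_0^\infty|\hat\nu(t)|^2e^{-t}\,dt\,.
\]
Suppose that $\cK\xi=\lambda\xi$ with $\xi\ne0$ and $\lambda\ne0$. Both $\xi$ and $i\xi$ lie in $\cY_\infty$, and $\nu\ge cP$. After rescaling $\xi$, we may therefore assume that $\nu+\zeta\xi$ is a probability density for all complex $|\zeta|<1$.

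A \emph{disc} is a family $(\sigma_\zeta)_{|\zeta|<1}$ of probability measures on $\RR$ such that $\sigma_0=\nu$ and $\zeta\mapsto\hat\sigma_\zeta(t)$ is holomorphic for each $t\ge0$. For a Schwartz function $f\ge0$, the function $\zeta\mapsto\int f\,d\sigma_\zeta$ is nonnegative and harmonic. Harnack's inequality gives
\begin{equation}\label{eq:harnack}
\sigma_\zeta\le\frac{1+|\zeta|}{1-|\zeta|}\,\nu\,.
\end{equation}
Thus $\zeta\mapsto\sigma_\zeta-\nu$ is locally bounded in $\cY_0^0$. It is holomorphic as a map into that space, because the functionals $\xi\mapsto\hat\xi(t)$ separate points. The derivative of $\Phi_E$ is complex linear everywhere. So $\Phi_E$ maps discs to discs, and acts by $\cK$ on their derivatives at $0$. Cauchy's estimate for the disc $\Phi_E^n(\nu+\zeta\xi)$ gives $|\lambda^n\hat\xi(t)|\le1$ for all $n$ and $t\ge0$. Hence $|\lambda|\le1$.

Suppose that $\lambda=1$. Then $\Phi_E$ preserves the nonempty convex set $\cD$ of discs with derivative $\xi$ at $0$. Give $\cD$ the topology of locally uniform convergence of $(\zeta,t)\mapsto\hat\sigma_\zeta(t)$. By \eqref{eq:harnack}, Cauchy's estimate and the Arzel\`a--Ascoli theorem, $\cD$ is compact. The action of $\Phi_E$ on it is continuous, since convolution and $J$ are weakly continuous. The Schauder--Tychonoff theorem now yields a disc in $\cD$ consisting of fixed points.

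Along this disc, $V(\sigma_\zeta)$ is harmonic and minimal at $0$, hence constant. So every $\sigma_\zeta$ minimizes $V$. But by Parseval's identity, the average of $Q(\sigma_\zeta)$ over $|\zeta|=\frac12$ is at least $Q(\nu)+\frac14\int_0^\infty|\hat\xi(t)|^2e^{-t}dt$. This contradicts the choice of $\nu$. Hence $\nu$ is stable.

\step{III} Suppose that $K<\infty$ and $|E|\ge2\sqrt K$. The recursion \eqref{eq:rde} preserves $I_0=[-K^{-1/2},K^{-1/2}]$. By Schauder's theorem, it has a fixed point supported on $I_0$. For this fixed point, $\cK^n\xi=m^n\EE[(\Psi_n)_*\xi]$, with $\Psi_n$ defined as in \eqref{eq:Lambda}. Each $M(B_i)$ maps $I_0$ into itself with derivative at most $1/K$. So $\|\Psi_n\|^2\ge K^n$, by \eqref{eq:deriv} at $x=0$.

Up to rotations of the circle, a matrix $\Psi$ acts as $x\mapsto x/\|\Psi\|^2$. Hence, if $f$ is Lipschitz on the circle and $\xi\in\cY_\infty$ has integral zero,
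\[
\Big|\int f\circ\Psi\,d\xi\Big|\le C\int\min\big(1,|x|\,\|\Psi\|^{-2}\big)P(dx)\le C\|\Psi\|^{-2}\log\big(e\|\Psi\|^2\big)\,.
\]
Applied to a Fourier coefficient of an eigenvector, this gives $|\lambda|^n\le Cn(m/K)^n$. As $m<K$, the fixed point is stable. In particular, $\nu_E$ is supported on $I_0$.
\end{proof}

It remains to produce fixed points. The next lemma extends Salez's count of atoms \cite{Sal20} to resolvents that diverge at any rate. The new difficulty is that large terms in \eqref{eq:rec} may cancel.

\begin{lemma}\label{lem:exist}
If $\Phi_E$ has no fixed point, then $E$ is an eigenvalue of a tree with at most $2^{d-1}\EE[D^2]/q_d$ vertices. If $D\in\{3,4\}$, then $\Phi_E$ has a fixed point for every $E$.
\end{lemma}

\begin{proof}
For $z=E+i\eta$ and $u\sim v$, define
\[
y_{uv}=\frac{\Im g_{u\to v}}{|g_{u\to v}|^2}\,,\qquad\kappa_{uv}=\frac{\Im g_{v\to u}}{\eta+\sum_{w\sim u}\Im g_{w\to u}}\,.
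\]
By \eqref{eq:rec},
\begin{equation}\label{eq:odds}
\sum_{v\sim u}\kappa_{uv}\le1\,,\qquad\frac{\kappa_{uv}}{1-\kappa_{uv}}=\frac{\Im g_{v\to u}}{y_{uv}}\,,\qquad G_{uu}=\frac{g_{u\to v}}{1-g_{u\to v}g_{v\to u}}\,.
\end{equation}
Mark $T$ with the values $g_{u\to v}$ and $G_{uu}$ in the Riemann sphere, with $\kappa_{uv}\in[0,1]$, and with the \emph{signs} $\one\{\Re g_{u\to v}\ge0\}$. Along some sequence $\eta\downarrow0$ the marked trees converge in law, and we may assume that they converge a.s. The limit is unimodular, and we keep the same notation for its marks.

Let $\alpha=\PP(g=\infty)$, where $g$ has the limit law of $g(z)$. If $\alpha=0$, the recursion passes to the limit and $\EE P_g$ is a fixed point of $\Phi_E$. So assume that $\alpha>0$, and put
\[
S=\{u:G_{uu}=\infty\}\,,\qquad\cI_v=\{u\sim v:g_{u\to v}=\infty\}\,,\qquad j_v=|\cI_v|\,.
\]
Given the degree $D$ of the root, $j_o$ is binomial with parameters $(D,\alpha)$. We need three local facts.

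\smallskip
(1) \emph{If $u,v\in S$ are neighbors, then $\kappa_{uv}+\kappa_{vu}=1$.} With $x=g_{u\to v}g_{v\to u}$, we have $x/(1-x)^2=G_{uu}G_{vv}\to\infty$, so $x\to1$. By \eqref{eq:odds}, the product of the two ratios $\kappa/(1-\kappa)$ equals $|x|^2$. The claim follows.

\smallskip
(2) \emph{If $u\in S$ and $v\notin S$ are neighbors, then $g_{u\to v}=\infty$ and $g_{v\to u}=0$.} This holds because $g_{u\to v}/g_{v\to u}=G_{uu}/G_{vv}\to\infty$, while $1/g_{u\to v}-g_{v\to u}=1/G_{uu}\to0$. By \eqref{eq:rec}, it follows that $j_v\ge2$. Conversely, $g_{u\to v}=\infty$ and $g_{v\to u}=0$ together imply $u\in S$.

Let $C$ be a finite component of $S$, with adjacency matrix $A_C$. By (2) and Schur's formula, $G|_{C\times C}=(A_C-E+o(1))^{-1}$. This matrix diverges, so $E$ is an eigenvalue of $A_C$.

\smallskip
(3) \emph{If $j_v\ge2$, then $\sum_{u\in\cI_v}\kappa_{uv}\ge1$.} Fix $u\in\cI_v$. By \eqref{eq:rec} and Cauchy--Schwarz, with all sums over $w\in\cI_v\setminus\{u\}$,
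\[
\frac1{\Im g_{v\to u}}\le(1+o(1))\frac{\big(\sum_w|g_{w\to v}|\big)^2}{\sum_w\Im g_{w\to v}}\le(1+o(1))\sum_w\frac1{y_{wv}}\,.
\]
By \eqref{eq:odds}, $\kappa_{uv}\ge(1-o(1))\,y_{uv}^{-1}\big/\sum_{w\in\cI_v}y_{wv}^{-1}$. Now sum over $u$.

\smallskip
Call $v$ \emph{clean} if $v\notin S$, $j_v\ge2$ and $\cI_v\subset S$. Suppose that $j_v\ge2$ and that the infinite marks entering $v$ all have the same sign. They then diverge within one quadrant and cannot cancel. So $G_{vv}=0$ and $g_{v\to u}=0$ for all $u\sim v$, and $v$ is clean. Thus
\begin{equation}\label{eq:clean}
\PP(o\text{ is clean}\mid D,j_o)\ge2^{1-j_o}\qquad\text{on }\{j_o\ge2\}\,.
\end{equation}

Let $C_o$ be the component of $o$ in $S$, and let $\deg_So$ be the number of its neighbors in $S$. By (3), (1) and the mass transport principle,
\[
\PP(o\text{ is clean})\le\EE\Big[\one_{o\in S}\sum_{v\sim o,\,v\notin S}\kappa_{ov}\Big]\le\EE\big[\one_{o\in S}(1-\tfrac12\deg_So)\big]\le\EE\Big[\frac{\one_{o\in S}}{|C_o|}\Big]\,.
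\]
The last step uses that a finite tree $C$ has $|C|-1$ edges, and that an infinite unimodular graph has expected degree at least $2$ \cite[Theorem 6.1]{AL07}.

Suppose that a.s.\ every finite component of $S$ has at least $s$ vertices. As $d\ge3$, at least $s+2$ edges leave each of them. Another mass transport gives
\begin{equation}\label{eq:count}
(s+2)\,\PP(o\text{ is clean})\le\EE Z\,,\qquad Z:=\one_{o\notin S}\deg_So\le j_o\one_{j_o\ge2}\,.
\end{equation}
The right side is at most $\alpha^2\EE D^2$. By \eqref{eq:clean}, the left side is at least $(s+2)2^{1-d}q_d\alpha^2$. So $s+2\le2^{d-1}\EE[D^2]/q_d$, which proves the first assertion.

Now let $D\in\{3,4\}$. We have $g=0$ whenever some of its $N$ inputs are infinite and these all have the same sign. With $x=1-\alpha$, this gives
\[
x\ge\min_{j=2,3}2\big[(1-\tfrac\alpha2)^j-(1-\alpha)^j\big]=x+\min\Big\{\frac{1-3x^2}2,\ \frac{1-x+3x^2-7x^3}4\Big\}\,.
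\]
Both polynomials decrease on $[0,1]$ and are positive at $\frac59$. Hence $x>\frac59$, and $r:=\alpha/(1-\alpha)<\frac45$.

If $E\ne0$, we may take $s=2$ in \eqref{eq:count}. If $o$ is not clean, then $Z=0$ when $j_o\le2$, and $Z\le j_o-1$ otherwise. By \eqref{eq:clean}, the conditional mean of $4\cdot\one\{o\text{ is clean}\}-Z$ given $j_o=2,3,4$ is therefore at least $1,-\frac54,-\frac{21}8$, respectively. Its means given $D=3$ and given $D=4$ are then at least positive multiples of
\[
3-\tfrac54r\qquad\text{and}\qquad6-5r-\tfrac{21}8r^2\,.
\]
Both are positive for $r<\frac45$, contradicting \eqref{eq:count}.

If $E=0$, then $g(i\eta)$ is purely imaginary. All signs agree, so $o$ is clean whenever $j_o\ge2$. Now \eqref{eq:count} with $s=1$ gives $\PP(j_o=2)\le\PP(j_o=4)$, which is false since $r^2<6$. Hence $\alpha=0$ for every $E$.
\end{proof}

\section{Analysis of the spectral type}\label{sec:type}

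Consider the Galton--Watson tree with offspring $N$, whose root we again call $o$. Let $g_v$ be the root resolvent of the subtree of descendants of $v$. For a path $o=v_0,\dots,v_n=v$, let $\beta_i$ be $z$ plus the sum of $g_w$ over the siblings $w$ of $v_i$, and set $\Psi_v=M(\beta_1)\cdots M(\beta_n)$. By \eqref{eq:rec},
\begin{equation}\label{eq:Theta}
\Theta_v:=|\Psi_ve_{g_v}|^{-1}=\frac{\br{g_v}}{\br{g_o}}\prod_{i<n}|g_{v_i}|\,.
\end{equation}
We use the standard many-to-one formula. The expectation of a sum over $|v|=n$ equals $m^n$ times the expectation for one path, along which the $\beta_i$ are i.i.d.\ and independent of the subtree at $v$, with $\EE P_{\beta_i}$ equal to the law of $B_i$.

The same statements hold for the \emph{real process} at $E\notin\cE$. This is obtained by placing i.i.d.\ values $X_v\sim\nu_E$ at depth $n$, and computing $X_u$ at smaller depths from \eqref{eq:rde}. In that case the matrix along the path is $\Psi_n$ of \eqref{eq:Lambda}.

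\begin{lemma}\label{lem:rate}
Let $c_n(z)=m^n\sup_{x\in\RR}\EE|\Psi_ne_x|^{-1}$, and let $E\notin\cE$. Then $c_n(E)^{1/n}\to\Lambda(E)$, and $\Lambda$ is continuous at $E$. If $\Lambda(E)<1$, then $c_n(z)\le Ce^{-cn}$ for all $n\ge2$ and all $z\in\overline\CC_+$ near $E$.
\end{lemma}

\begin{proof}
Let $\Xi(\Psi)=\int|\Psi e_x|^{-1}P(dx)$. Under $P$, the direction of $e_x$ is uniform. So the singular value decomposition gives
\[
\|\Psi\|^{-1}\le\Xi(\Psi)\le C\|\Psi\|^{-1}\log(e\|\Psi\|)\le C_\epsilon\|\Psi\|^{\epsilon-1}\,.
\]
By Jensen's inequality, $a_n=m^n\EE\|\Psi_n\|^{-1}$ and $b_n=m^n\EE\,\Xi(\Psi_n)$ have the same growth rate $\Lambda$. Both are continuous in $z$. Also $b_n\le c_n$, and $c_n$ is submultiplicative. We claim that $c_{n+2}\le Cb_n$, uniformly for $z$ near $E$.

For such $z$, the density of $B_i$ is at most $CP$, as it is bounded in $\cY_1$. We have $M(B_1)M(B_2)(x,1)=u\cdot(-1,w)$, where $u=x+B_2$ and $w=B_1-1/u$. So, for fixed $\Psi$,
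\[
\EE|\Psi M(B_1)M(B_2)e_x|^{-1}\le C\int\frac{dw}{|\Psi(-1,w)|}\int\frac{\br x\,du}{|u|\,\br{u-x}^2\br{w+1/u}^2}\,.
\]
Recall that $\int\br u^{-1}\br{u-x}^{-2}du\le C\br x^{-1}$. Hence the range $|u|\ge1$ contributes at most $C\br w^{-2}$ to the inner integral. On $|u|<1$, the substitution $u\mapsto-1/u$ and the same inequality give at most $C\br w^{-1}$. The double integral is thus at most $C\,\Xi(\Psi)$, proving the claim.

It follows that $\Lambda=\lim_n c_n^{1/n}=\sup_na_n^{1/n}=\inf_n(Cb_n)^{1/(n+2)}$, which is continuous. If $\Lambda(E)<1$, then $c_{n+2}(z)\le\frac12$ for some $n$ and all $z$ near $E$. Submultiplicativity gives the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:crit}}]
Continuity is part of Lemma \ref{lem:rate}. By unimodularity, a property that holds a.s.\ at the root holds a.s.\ at all vertices. So it suffices to determine the type of $\mu_o$.

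(a) For a.e.\ $E$, the limit $g(E+i0)$ exists and is finite a.s. Fix such an $E\in\Sigma\setminus\cE$. The probability $s$ that this limit is real satisfies $s=\varphi(s)$, so $s\in\{0,1\}$. We show that $s=1$ implies $\Lambda(E)\le1$.

Assume that $s=1$. Then $g(E+i0)$ has law $\nu_E$. For $z=E+i\eta$, let $\iota_v=\Im g_v/\br{g_v}^2>0$. By \eqref{eq:rec} and \eqref{eq:Theta}, $\iota_o\ge\Theta_v^2\iota_v$. Fix $n$ and $\epsilon\in(0,1)$, and choose $y>0$ with
\[
\PP(\iota_o>y)\le\epsilon\le\PP(\iota_o\ge y)\,.
\]
Mark each vertex $v$ at depth $n$ with probability exactly $\epsilon$, using only $\iota_v$ and an independent coin, so that marked vertices have $\iota_v\ge y$. Let $Y$ be the number of marked vertices with $\Theta_v>1$. If $Y\ge1$ then $\iota_o>y$. Given the first $n$ generations, the marks are independent. Hence
\[
\epsilon\ge\PP(Y\ge1)\ge\EE Y-\EE Y(Y-1)\ge\EE Y-C_n\epsilon^2\,,
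\]
where $C_n$ is the second moment of the size of generation $n$.

Let $\eta\downarrow0$. Along a subsequence, the law of $g_v$ given that $v$ is marked converges to a law on $\RR$. The matrix along the path is independent of it and converges in law to $\Psi_n$. So $\liminf\EE Y\ge\epsilon m^n\inf_x\PP(|\Psi_ne_x|<1)$ along this subsequence. Dividing by $\epsilon$ and letting $\epsilon\downarrow0$, we obtain
\begin{equation}\label{eq:nores}
m^n\inf_{x\in\RR}\PP\big(|\Psi_ne_x|<1\big)\le1\qquad\text{for all }n\,.
\end{equation}

By Proposition \ref{prop:smooth}, the density of $B_i$ is at least $cP$. Apply four independent steps $(a,b)\mapsto(-b,a+Bb)$ to a unit vector. With probability at least $c$, the first step gives $|a|\le1\le|b|\le3$. The second then gives $|a|\le3$, with $b$ having density at least $c$ on $[-1,1]$. After the third, the law of the vector dominates $c|w_1|\,dw$ on $[-1,1]^2$. After the fourth, it dominates
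\[
c\Big(\int_{-1}^1|w_2+tw_1|\,dt\Big)dw\ \ge\ c|w|\,dw\qquad\text{on }\{|w|\le\tfrac12\}\,.
\]
For any $\Psi\in SL_2(\RR)$, the set $\{|w|\le\frac12,\ |\Psi w|<1\}$ contains a centered rectangle with sides $\frac12$ and $\frac12\|\Psi\|^{-1}$. Therefore $\PP(|\Psi_{n+4}e_x|<1)\ge c\,\EE\|\Psi_n\|^{-1}$ for all $x$. With \eqref{eq:nores}, this gives $\Lambda(E)\le1$.

Consequently, for a.e.\ $E$ in the set in (a), we have $\Im g(E+i0)>0$ a.s. So the absolutely continuous part of $\mu_o$ has an a.e.\ positive density there. For such $E$, the density of $\nu_E$ agrees a.e.\ with the mean of the Cauchy densities $P_{g(E+i0)}$. A convolution integral of two or more densities is unaffected by changing them on null sets. So Tonelli's theorem and \eqref{eq:density} give
\[
\frac1\pi\EE\,\Im G_{oo}(E+i0)=\sum_jq_j\,\nu_E^{*j}(-E)=\varrho(E)\,.
\]
On this set, the mean of the absolutely continuous part of $\mu_o$ is thus all of $\mu$. Hence the singular part vanishes there a.s.

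(b) Suppose that $\Lambda(E)<1$, and let $z\in\CC_+$ be near $E$. Consider a path $o=v_0,\dots,v_n=v$ in $T$, with $n\ge3$. Now let $\beta_i$ be $z$ plus the sum of $g_{w\to v_i}$ over the neighbors $w$ of $v_i$ off the path. The restriction of $G$ to the path is the inverse of the tridiagonal matrix with diagonal entries $-\beta_i$ and off-diagonal entries $1$. Hence
\[
G_{ov}=\frac{\pm1}{\beta_0Q_1-Q_2}\,,\qquad(-Q_2,Q_1)=M(\beta_1)\cdots M(\beta_{n-1})(-1,\beta_n)\,.
\]
This matrix is invertible whenever $\beta_0\in\CC_+$ and the other $\beta_i$ lie in $\overline\CC_+$. The identity $\sum_i\Im\beta_i\,|G_{ov_i}|^2=\Im G_{oo}$ gives $|G_{ov}|^2\le1/(\Im\beta_0\,\Im\beta_n)$. So $G_{ov}$ is bounded and holomorphic in $\beta_1,\dots,\beta_{n-1}$, and equals its average when these are replaced by independent real variables with laws $P_{\beta_i}$. The same can then be done for $\beta_n$, in which the only pole lies in the open lower half-plane.

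Now $Q_1,Q_2$ are real, and the imaginary part of the averaged expression has modulus $\pi|Q_1|^{-1}P_{\beta_0}(Q_2/Q_1)$. The expected number of paths is $m^{n-1}\EE D$. In the many-to-one formula the $\beta_i$ are independent, and $\EE P_{\beta_0}=\EE P_{\beta_n}=J\nu_z\le CP$. Averaging over $\beta_0$ thus gives at most $C|(Q_1,Q_2)|^{-1}$. By Lemma \ref{lem:rate},
\[
\EE\sum_{|v|=n}|\Im G_{ov}(z)|\le Cc_{n-1}(z)\le Ce^{-cn}\,.
\]

Let $\mu_{ov}$ be the real signed measure with Stieltjes transform $G_{ov}$, and let $I$ be a small open interval around $E$. By Stieltjes inversion and Fatou's lemma, $\EE\sum_{|v|=n}|\mu_{ov}|(I)\le Ce^{-cn}$. Therefore, a.s.,
\[
\sum_v\sup_{t\in\RR}\big|\langle\delta_v,e^{-itA}\one_I(A)\delta_o\rangle\big|\le\sum_v|\mu_{ov}|(I)<\infty\,.
\]
The orbit of $\one_I(A)\delta_o$ under $e^{-itA}$ is then precompact. By the RAGE theorem, $\mu_o$ is pure point on $I$. Countably many such intervals cover $\{\Lambda<1\}$.
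\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(b)}]
By Proposition \ref{prop:crit}(a), and since $\mu(\RR\setminus\Sigma)=0$, it suffices to show that $\Lambda(E)>1$ for $E\in(-d,d)\setminus\cE$.

Consider the real process at $E$, to depth $n$. Write $v^-$ for the parent of $v$, adding an extra parent $o^-$ for the root. Put $\psi(o^-)=1$ and $\psi(v)=-X_v\psi(v^-)$. By \eqref{eq:rde},
\begin{equation}\label{eq:eig}
\psi(v^-)+\sum_{w:\,w^-=v}\psi(w)=E\psi(v)\qquad\text{for }0\le|v|<n\,.
\end{equation}
By \eqref{eq:Theta}, $|(\psi(v^-),\psi(v))|=\br{X_o}\Theta_v$. Let $\phi$ be any solution of \eqref{eq:eig} with $\phi(o^-)=0$ and $\phi(o)=1$. The Wronskian $\psi(v^-)\phi(v)-\psi(v)\phi(v^-)$ equals $1$ at $v=o$, and its value at $v$ is the sum of its values at the children of $v$. Hence
\begin{equation}\label{eq:wronski}
1\le\br{X_o}\,\max_{|v|=n}\big|(\phi(v^-),\phi(v))\big|\sum_{|v|=n}\Theta_v\,,\qquad\text{while}\quad\EE\sum_{|v|=n}\Theta_v\le c_n(E)\,.
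\end{equation}
By Lemma \ref{lem:rate}, it is enough to find $\phi$ with $|\phi(v)|\le C\gamma^{|v|}$, for deterministic $C$ and $\gamma<1$.

At each vertex $v$, give the first $k$ children the value $(E\phi(v)-\phi(v^-))/k$, and give the other children the value $0$. Then \eqref{eq:eig} holds. Define $u_{-1}=0$, $u_0=1$ and $ku_{j+1}=Eu_j-u_{j-1}$. Follow the pair $(\phi(v^-),\phi(v))$ along a ray, starting from a value $(0,y)$. After $j$ steps among first $k$ children, it equals $(yu_{j-1},yu_j)$. A step to any other child gives $(yu_j,0)$, and the next step gives $(0,-yu_j/k)$ or $(0,0)$. So it suffices to prove that $|u_j|/k\le\gamma^{j+2}$ for all $j\ge0$.

As $|E|<k+1$, the roots $r_\pm$ of $kr^2-Er+1$ lie in the open unit disc. Their product is $1/k$, and $u_j=\sum_{a+b=j}r_+^ar_-^b$. Thus $u_j$ decays exponentially. Moreover, $\sum_{a+b=j}|r_+|^a|r_-|^b$ increases when the two moduli move apart with their product fixed. Comparison with the pair $(1,1/k)$ gives
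\[
|u_j|\le\sum_{b=0}^jk^{-b}<\frac k{k-1}\le k\,.
\]
These two facts yield the required $\gamma<1$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:sharp}}]
(a) If $\Delta\le1+d^2/4$, then $\Sigma\subset(-d,d)$ and Theorem \ref{thm:main} applies.

For the other case, use \eqref{eq:wronski} with the solution $\phi$ that takes equal values on siblings. A vertex with $j$ children then multiplies the pair $(\phi(v^-),\phi(v))$ by
\[
L_j=\begin{pmatrix}0&1\\-1/j&E/j\end{pmatrix}.
\]
For $E\in\overline\Sigma$, the matrix $L_K$ has spectral radius $K^{-1/2}$. Fix $h$ such that $\|L_K^h\|\le\frac12$ on $\overline\Sigma$, and then $a$ such that $K^h2^{-a}\le\frac14$. If $q_\Delta$ is close enough to $1$, the $a$-th powers of the norms of the products along all paths of length $h$ have expected sum at most $\frac12$. By independence,
\[
\EE\sum_{|v|=nh}\big|(\phi(v^-),\phi(v))\big|^a\le2^{-n}\,.
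\]
So, with probability at least $\frac12$, the maximum in \eqref{eq:wronski} at depth $nh$ is at most $2^{(1-n)/a}$. This gives $c_{nh}(E)\ge c\,2^{n/a}$. Hence $\Lambda>1$ on $\Sigma\setminus\cE$.

(b) Let $E=\pm2\sqrt K$. By Step III of \S\ref{sec:esd}, $E$ is regular and each $M(B_i)$ preserves $I_0$. So $r_n=m^n\EE\sup_{I_0}(\Psi_n')^{1/2}$ is submultiplicative. By \eqref{eq:deriv} at $x=0$, it dominates $m^n\EE\|\Psi_n\|^{-1}$. Thus
\begin{equation}\label{eq:edge}
\Lambda(E)^n\le r_n=\EE\sum_{|v|=n}\ \sup_{X_v\in I_0}\ \prod_{i<n}|X_{v_i}|\,.
\end{equation}
Let $x_0=K^{-1/2}$ and $x_{i+1}=1/(2\sqrt K-kx_i)$. This sequence decreases to the smaller root of $kx^2-2\sqrt Kx+1$. That root is less than $1/k$, because $2\sqrt K>k+1$. Fix $n$ with $\prod_{i=1}^n(kx_i)\le\frac12$. The sum in \eqref{eq:edge} is at most $\frac12$ if all vertices of depth less than $n$ have $k$ children, and it is always at most $K^{n/2}$. So $\Lambda(E)<1$ when $q_d$ is close enough to $1$. By continuity, $\Lambda<1$ near $E$, and Proposition \ref{prop:crit}(b) applies.
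\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:34}}]
By Lemma \ref{lem:exist} and the proof of Theorem \ref{thm:main}(a), every energy is regular. So $\cE=\emptyset$, and Theorem \ref{thm:main} gives all claims but the last. If $q_4\le\frac1{10}$, then $p_3=4q_4/(3+q_4)\le\frac4{31}$. The bound \eqref{eq:edge} with $n=1$ gives
\[
\Lambda(\pm2\sqrt3)\le\EE\Big[\frac{\sqrt3\,N}{6-N}\Big]=\frac{\sqrt3}2(1+p_3)\le\frac{35\sqrt3}{62}<1\,,
\]
and we conclude by Proposition \ref{prop:crit}.
\end{proof}

\end{document}
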